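\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\sq}{\sqrt{-1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Uniformly RC-positive K\"ahler metrics]{Uniformly RC-positive K\"ahler metrics on rationally connected manifolds}
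\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we show that every K\"ahler class on a rationally connected projective manifold contains a K\"ahler metric with uniformly RC-positive curvature. Together with a theorem of X.~Yang, this characterizes rational connectedness, in every dimension, by a pointwise condition on the curvature of a K\"ahler metric.
\end{abstract}
\maketitle
{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

A projective manifold is \emph{rationally connected} when every pair of its points lies on a rational curve. The projective spaces and the Fano manifolds can be recognized by the curvature of a K\"ahler metric, through positive bisectional curvature and positive Ricci curvature respectively. Our aim is to give such a description of rationally connected manifolds. The relevant curvature condition is due to Yang \cite{Yang20}.

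\begin{definition}
Let $h$ be a Hermitian metric on a complex manifold $X$, with Chern curvature $R$. We say that $h$ is \emph{uniformly RC-positive} if each tangent space $T_xX$ contains a vector $u$ with
\[
R(u,\bar u,v,\bar v)>0\quad\text{for all }v\in T_xX\setminus\{0\}.
\]
\end{definition}

The main theorem of \cite{Yang20} concerns a compact K\"ahler manifold $X$ with a uniformly RC-semi-positive Hermitian metric which is uniformly RC-positive outside a relatively compact subset of a strongly pseudoconvex domain. It asserts that $X$ has a uniformly RC-positive \emph{Hermitian} metric, and that $X$ is therefore projective and rationally connected. Yang also obtained a Finsler converse and asked for a Hermitian one.

Since then, Li--Zhang--Zhang \cite{LZZ} have characterized rational connectedness by mean curvature positivity of $T_X$, and Wu \cite{Wu26} has weakened Yang's hypothesis to uniform weak RC-positivity. Recently Qing--Sun--Zhou \cite{QSZ26} answered Yang's question: every rationally connected manifold has a uniformly RC-positive Hermitian metric. Like Yang's metric, theirs is produced by a conformal change, an operation that destroys the K\"ahler condition.

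K\"ahler metrics of positive holomorphic sectional curvature are uniformly RC-positive \cite[Theorem~5.1]{Yang20}. Such metrics have been constructed on special manifolds: Hirzebruch surfaces \cite{Hit75}, certain projective bundles \cite{AHZ18}, and iterated point blow-ups of toric manifolds \cite{Zha26}. The last class contains all rational surfaces. Our main result covers all rationally connected manifolds and all K\"ahler classes.

\begin{theorem}\label{main}
Let $X$ be a connected compact K\"ahler manifold of positive dimension. The following statements are equivalent.
\begin{enumerate}
\item $X$ is projective and rationally connected.
\item Every K\"ahler class of $X$ contains a uniformly RC-positive K\"ahler metric.
\item $X$ has a uniformly RC-positive K\"ahler metric.
\end{enumerate}
\end{theorem}

The implication $(3)\Rightarrow(1)$ is Yang's, and the new implication is $(1)\Rightarrow(2)$. It contains the existence theorem of \cite{QSZ26} quoted above, and it strengthens the conclusion of Yang's main theorem.

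\begin{corollary}
Under the hypotheses of Yang's theorem, the uniformly RC-positive metric can be chosen to be K\"ahler and to lie in any prescribed K\"ahler class.
\end{corollary}

Standard properties of rational connectedness \cite[Chapters~IV and~V]{Kol96} give a second consequence.

\begin{corollary}
Every Fano manifold has a uniformly RC-positive K\"ahler metric. Among projective manifolds, the existence of such a metric is invariant under birational maps and under smooth projective deformations.
\end{corollary}

\begin{remark}
In (2), uniform RC-positivity cannot be replaced by positive, or even nonnegative, holomorphic sectional curvature. Let $X$ be the blow-up of $\P^2$ at the base points of a general pencil of quartics. The fibre class is nef and has intersection number $-4$ with $c_1(X)$. K\"ahler classes close to it thus have negative total scalar curvature, and Berger's averaging formula applies.
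\end{remark}

The proof of Theorem~\ref{main} is a direct construction. Near a very free rational curve $\Gamma$ we use Calabi's ansatz \cite{Cal79} with one conical point. This metric stays uniformly RC-positive however we change it in the directions transverse to $\Gamma$. Away from $\Gamma$, small-scale oscillations make the metric uniformly RC-positive outside finitely many discs, along which it degenerates in the normal directions. We join these discs to $\Gamma$ by an open holomorphic curve, which we make totally geodesic. The degenerations can then be moved along this curve to $\Gamma$, where they are removed.

Very free curves and scalar perturbations are also the starting point of \cite{QSZ26}. Moving a defect along a path by subharmonic functions goes back to Greene--Wu \cite{GW75}. The oscillations and logarithmic cut-offs are in the spirit of \cite{Gro86,BH22}.

The paper is arranged as follows. Sections~\ref{s2} and~\ref{s3} contain local tools. Section~\ref{s4} constructs the metric near $\Gamma$, and Sections~\ref{s5} and~\ref{s6} treat the rest of $X$. The connecting curve is built in Section~\ref{s7}, and Theorem~\ref{main} is proved in Section~\ref{s8}.

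\section{Local deformations of K\"ahler metrics}\label{s2}

Throughout, $n=m+1\ge2$. A \emph{potential} of a K\"ahler metric $g$ is a local function $P$ with $g_{k\bar l}=P_{k\bar l}$. We write $R(u,v)=R(u,\bar u,v,\bar v)$. A vector $u$, or the line it spans, is called \emph{positive} if $R(u,v)>0$ for all $v\ne0$. Subscripts denote derivatives, and $\Delta=\p_z\p_{\bar z}$. The letters $c,C$ denote positive constants that may change from line to line.

If $V$ is a holomorphic extension of $v$ along a holomorphic disc tangent to $u$, then
\begin{equation}\label{lower}
R(u,v)=-(|V|^2)_{u\bar u}+|\nabla_uV|^2\ \ge\ -(|V|^2)_{u\bar u}.
\end{equation}
For fixed $V$ the last expression is \emph{linear} in the metric. In a chart we put
\[
D\psi(u,v)=-\psi_{u\bar uv\bar v}.
\]
Thus $R\ge DP$. Adding a $C^3$-small function $\psi$ to $P$ changes $R$ by $D\psi+O(\|\psi\|_{C^3})$.

\begin{lemma}\label{cut}
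Let $d$ be the distance to a real submanifold $W$ of a chart. Let $\psi$ be smooth and compactly supported, with $\psi=O(d^4)$. For every $\eps>0$ there is a cut-off function $0\le\chi\le1$, equal to $1$ near $W$ and supported in $\{d<\eps\}$, such that
\[
\|\chi\psi\|_{C^3}<\eps,\qquad |D(\chi\psi)-\chi D\psi|<\eps .
\]
\end{lemma}

\begin{proof}
Take $\chi=\chi_0(L^{-1}\log d)$ with $L$ large, where $\chi_0=1$ on $(-\infty,-2]$ and $\chi_0=0$ on $[-1,\infty)$. Its derivatives of order $j\ge1$ are $O(L^{-1}d^{-j})$.
\end{proof}

We often apply this to $\psi=-M\kappa\varrho^2$, where $M>0$, $\kappa\ge0$ is a cut-off function, and $\varrho\ge0$ is smooth and comparable to $d^2$. We call this \emph{bending along $W$}. It is arbitrarily small in the $C^1$ norm of the metric, and it decreases $R$ by an arbitrarily small amount. On $W$ it increases $R(u,v)$ by
\[
2M\kappa\bigl(\varrho_{u\bar u}\varrho_{v\bar v}+|\varrho_{u\bar v}|^2+|\varrho_{uv}|^2\bigr).
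\]
If $W$ is a point or a real curve and $M$ is large, bending makes the bisectional curvature positive near $W\cap\{\kappa=1\}$.

The next lemma treats potentials on $\C_z\times\C^m_w$ that are radial in $w$. Put $t=\log|w|^2$ and $E=\sum w_i\p_{w_i}$, and write $v=(v_z,v')$. For a smooth function $f(z,t)$ with $f_t\le0$ and of at most linear growth as $t\to-\infty$, set
\begin{equation}\label{Qf}
Q_f(z,t)=\int_{-\infty}^te^{t'-f(z,t')}\,dt',\qquad F=f+f_t .
\end{equation}
One recovers $f$ from $F$ by averaging:
\begin{equation}\label{avg}
f(z,t)=\int_0^\infty F(z,t-x)e^{-x}\,dx .
\end{equation}

\begin{lemma}\label{radial}
There is an absolute constant $C$ with the following property. Consider $P=A(z)+Q_f$ and $u=\p_z+\mu E$ at a point with $w\ne0$, and put $a=\Delta A>0$. Suppose that, for some $\eps,\kappa\in(0,1]$ and $M\ge1$,
\begin{enumerate}
\item $a,\ a^{-1},\ |\nabla a|,\ |\mu|\le M$ and $-\Delta\log a\ge\kappa$;
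\item for $t'\le t$, the derivatives of $f$ of orders $1$ to $4$ at $(z,t')$ are bounded by $\eps M(1+t-t')$;
\item $\nu:=\min(f_{u\bar u},F_{u\bar u})\ge\eps/M$;
\item $C\eps M^Ce^{t-f}\le\kappa$.
\end{enumerate}
Then $P$ is strictly plurisubharmonic at the point, and each $v$ has a holomorphic extension $V$ with
\begin{equation}\label{radest}
-(|V|^2)_{u\bar u}\ge\tfrac12\kappa a|v_z|^2+\tfrac12\nu e^{-f}|v'|^2 .
\end{equation}
If $w=(w_1,0,\dots,0)$, the components of $V$ are those of $v$ times exponential functions whose logarithmic derivatives are at most $CM^C$.
\end{lemma}

\begin{proof}
Assume $w=(w_1,0,\dots,0)$, write $Q=Q_f$, and use the disc $\zeta\mapsto(z+\zeta,e^{\mu\zeta}w)$. Along it,
\[
|V|^2=a|V_z|^2+Q_{tt}\Bigl|\frac{V_1}{w_1}\Bigr|^2+e^{-f}\sum_{i\ge2}|V_i|^2+Q_{z\bar z}|V_z|^2+2\Re\Bigl(Q_{zt}V_z\frac{\bar V_1}{\bar w_1}\Bigr).
\]
Here $Q_{tt}=e^{t-f}(1-f_t)$. Since $0<(1-f_t)^{-1}\le1$,
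\[
-(\log Q_{tt})_{u\bar u}\ge f_{u\bar u}+\frac{(f_t)_{u\bar u}}{1-f_t}\ge\nu .
\]
Choose the exponential factors so that each of the first three terms of $|V|^2$ is critical at $\zeta=0$. These terms then contribute at least twice the right side of \eqref{radest}.

For $t'\le t$ we have $f(z,t')\ge f(z,t)$. Hence (2) shows that $Q_{z\bar z}$, $Q_{zt}$ and their first two derivatives along the disc are $O(\eps M^Ce^{t-f})$. So the last two terms contribute
\[
O(\eps M^C)\bigl(e^{t-f}|v_z|^2+e^{(t-f)/2}|v_z|\,e^{-f/2}|v'|\bigr).
\]
By (3), (4) and the Cauchy--Schwarz inequality, this is absorbed by the first three. The same bounds show that $|V|^2$ is positive definite.
\end{proof}

\section{Uniformly RC-positive smoothings of conical points}\label{s3}

Fix positive integers $a_0,\dots,a_m$. Let $\C^*$ act on $\C^n$ by $\lambda\cdot x=(\lambda^{a_i}x_i)$, with generator $\xi=\sum a_ix_i\p_{x_i}$. A \emph{cone of degree $c$} is a positive, smooth, strictly plurisubharmonic function $\Phi$ on $\C^n\setminus\{0\}$ with $\Phi(\lambda\cdot x)=|\lambda|^{2c}\Phi(x)$. Then $\sigma=c^{-1}\log\Phi$ satisfies $\xi\sigma=1$, and $\p\bp\sigma$ is semipositive with kernel $\C\xi$. In particular all positive powers of a cone are cones. Asymptotic estimates near $0$ or $\infty$ are understood with all derivatives, after the action has moved the point to a fixed annulus.

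\begin{definition}
A K\"ahler metric on a punctured neighbourhood of $0$ has a \emph{conical point} at $0$ if it has a potential
\begin{equation}\label{cone}
P=\Phi-\Phi'+O(\Phi^3),
\end{equation}
where $\Phi$ and $\Phi'$ are cones of degrees $1/8$ and $1/4$.
\end{definition}

Along an orbit, take $V=\lambda^{-1/8}\lambda_*v$ in \eqref{lower}. The term $\Phi$ contributes a constant to $|V|^2$, and $-\Phi'$ contributes a negative multiple of $|\lambda|^{1/4}$. Hence, near a conical point,
\begin{equation}\label{conepos}
R(\xi,v)\ge c\,\Phi\,|v|^2 .
\end{equation}
It follows that every vector $\xi+O(\Phi^2)$ is positive there.

\begin{lemma}\label{model}
There are a cone $\Phi_0$ of degree $1/2$, depending only on the $|x_i|$, and a uniformly RC-positive K\"ahler metric on $\C^n$ with potential $P_0=\Phi_0+O(\log\Phi_0)$ at infinity. This metric has positive vectors of the form $\xi+o(1)$ at infinity.
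\end{lemma}

\begin{proof}
We use a K\"ahler quotient of flat $\C^{n+1}$, in the toric coordinates of \cite{Gui94}. Put $b_i=2a_i-1$ and
\[
P_0=\min_{\rho>0}\Bigl(\sum|x_i|^2\rho^{-b_i}+\rho-\log\rho\Bigr),\qquad
\Phi_0=\min_{\rho>0}\Bigl(\sum|x_i|^2\rho^{-b_i}+\rho\Bigr).
\]
Both expressions are strictly convex in $\log\rho$. Smoothness and the asymptotic formula follow from the implicit function theorem and scaling.

At the first minimum put $\mu_i=|x_i|^2\rho^{-b_i}$ and $l=\sum b_i\mu_i$, so that $\rho=1+l$. With $s_i=\log|x_i|^2$ we have $\mu_i=\p P_0/\p s_i$ and $s_i=\log\mu_i+b_i\log(1+l)$. In the frame $x_i\p_{x_i}$ the metric is therefore $W^{-1}$, where
\[
W=\diag(1/\mu_i)+\frac{bb^T}{1+l}.
\]
Locally $W$ is comparable to $\diag(1/\mu_i)$, so $P_0$ is strictly plurisubharmonic everywhere. The same argument, with $l$ in place of $1+l$, applies to $\Phi_0$.

Let $u=\sum(W\mu)_i\,x_i\p_{x_i}$. Since $(W\mu)_i=1+b_il/(1+l)$, we have $u/2=\xi+o(1)$ at infinity. Differentiate along the straight line in $s$-space with direction $W\mu$, and put $S=\sum b_i^2\mu_i$. At the given point,
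\[
\dot\mu=\mu,\qquad \dot W=-W+\frac{bb^T}{(1+l)^2},\qquad
\ddot\mu_i=\mu_i-\frac{l\,b_i\mu_i}{(1+l)(1+l+S)} .
\]
The form $R(u,\cdot)$ has matrix $W^{-1}(\ddot W-\dot WW^{-1}\dot W)W^{-1}$, and substitution gives
\[
\ddot W-\dot WW^{-1}\dot W=\frac{1}{(1+l)(1+l+S)}\Bigl(l\diag(b_i/\mu_i)+\frac{1-l}{1+l}\,bb^T\Bigr).
\]
By Cauchy--Schwarz, $bb^T\le l\diag(b_i/\mu_i)$. So this matrix is at least $cW$, locally uniformly on $\C^n\setminus\{0\}$. By continuity $u$ is positive on the coordinate hyperplanes as well. At the origin, $P_0=1+|x|^2-\frac12(\sum b_i|x_i|^2)^2+O(|x|^6)$ has positive bisectional curvature.
\end{proof}

\begin{proposition}\label{smooth}
A potential \eqref{cone} can be changed in an arbitrarily small neighbourhood of $0$ so that it defines a smooth, uniformly RC-positive K\"ahler metric on that neighbourhood.
\end{proposition}

\begin{proof}
Put $\sigma_0=2\log\Phi_0$ and $\sigma_1=8\log\Phi$. Choose $\eps$ small and then $L$ large. Let $\theta$ be a fixed function increasing from $0$ to $1$ on $[-1,1]$, evaluated at $\eps(\sigma_1+L)$. Define
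\[
\sigma=(1-\theta)\sigma_0+\theta\sigma_1,\qquad
h(\sigma)=\frac\sigma8-\frac3{8\eps}\log\bigl(1+e^{-\eps(\sigma+L)}\bigr).
\]
Then $1/8<h'<1/2$, the quantity $\nu=-h''$ is comparable to $\eps e^{-\eps|\sigma+L|}$, and $h''',h''''=O(\eps\nu)$. In an invariant frame the Levi form of $e^{h(\sigma)}$ is $e^hN$, where
\[
N=h'\,\p\bp\sigma+(h'^2+h'')|\p\sigma|^2 .
\]
The form $N$ is uniformly positive, $N_{\xi\bar\xi}=O(\eps\nu)$, and $-(h\circ\sigma)_{\xi\bar\xi}=\nu(1+O(\eps))$. Take $V$ to be an invariant field times a holomorphic function $k$ such that $e^h|k|^2$ is critical at the point. Then \eqref{lower} gives $R(\xi,v)\ge\frac12\nu|v|^2$.

We now attach the two ends. Put $x=e^{-\eps|\sigma+L|}$. For $|\sigma+L|\ge L/2$,
\[
e^h=\hat\Phi+\Psi,\qquad \Psi=-\frac3{8\eps}\,x\hat\Phi\,(1+O(x)),
\]
where $\hat\Phi=\Phi$ at the outer end and $\hat\Phi=e^{3L/8}\Phi_0$ at the inner end. At the outer end let $\hat P=P$. At the inner end let $\hat P$ be the constant multiple of the pull-back of $P_0$ by $e^L\in\C^*$ which is asymptotic to $\hat\Phi$. Switch on the term $\hat P-\hat\Phi$ over a unit interval of $\sigma$ at $|\sigma+L|=L/2$. Its relative size there is $O(e^{-L/16})=o(\nu)$, so $\xi$ stays positive.

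Beyond these intervals the potential is $\hat P+\Psi$. Let $u=\xi+o(1)$ be positive for $\hat P$, and choose $V$ with $\nabla_uV=0$ for $\hat P$. For the exact cone $\hat\Phi$ and $u=\xi$, the term $-x\hat\Phi$ contributes $\eps^2(x\hat\Phi)_{v\bar v}>0$ to the last expression in \eqref{lower}. Hence $\Psi$ contributes positively as long as $-2L+C\le\sigma\le-C$, where $C$ does not depend on $L$. At these two levels the relative size of $\Psi$ is $O(e^{-\eps L})$. For large $L$ we may therefore cut it off there without losing the positivity of $\hat P$.
\end{proof}

\section{K\"ahler metrics near a very free rational curve}\label{s4}

From now on $X$ is a rationally connected projective manifold of dimension $n\ge2$, with a K\"ahler form $\omega$. Every metric constructed below has the form $\omega+\sq\p\bp\psi$ for a global continuous function $\psi$.

There is a smooth rational curve $\Gamma\subset X$ with normal bundle $\bigoplus_{i=1}^m\mathcal O(a_i)$, where all $a_i\ge1$. For $n\ge3$ this is \cite[Theorem~IV.3.9]{Kol96}. For $n=2$, pull back a general line of $\P^2$, or a general section of positive self-intersection of a Hirzebruch surface.

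Fix $q\in\Gamma$. Take coordinates $x$ at $q$ such that $\Gamma$ is the $x_0$-axis and $\p_{x_1},\dots,\p_{x_m}$ generate the summands of the normal bundle. We use the weights $a_0=1,a_1,\dots,a_m$. Glue the chart with coordinates $x_0$ and $Y_i=x_i/x_0^{a_i}$ to a neighbourhood of $\Gamma\setminus\{q\}$. In the resulting manifold the closure of $\Gamma\setminus\{q\}$ has trivial normal bundle. By \cite{Kod62} it has a neighbourhood $\P^1\times B$, where $B\subset\C^m$ is a ball. We obtain a holomorphic map $\pi:\P^1_z\times B_y\to X$ which contracts $\{\infty\}\times B$ to $q$ and embeds $\C\times B$. We identify $\C\times B$ with its image, and shrink $B$ when needed. We may normalize the coordinates so that, with $\zeta=1/z$,
\[
x_0=\zeta(1+O(\zeta)),\qquad Y=y+O(\zeta).
\]

Let $2\pi\gamma$ be the area of $\Gamma$. Choose a smooth function $\Theta$ on $[0,\gamma]$ vanishing at both ends, with $\Theta''<0$, $\Theta'(0)=1/8$ and $\Theta'(\gamma)=-1$. Solve $G''=\Theta(G')$ with $0<G'<\gamma$ and $G(-\infty)=0$. Then
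\[
G(\sigma)=g_1e^{\sigma/8}-g_2e^{\sigma/4}+O(e^{3\sigma/8})\qquad(\sigma\to-\infty)
\]
with $g_1,g_2>0$. Also $G(\sigma)=\gamma\sigma+\mathsf A(e^{-\sigma})$, where $\mathsf A$ is smooth up to $0$ and $\mathsf A'(0)>0>\mathsf A''(0)$. For a strictly plurisubharmonic function $\phi(y)$, put
\begin{equation}\label{calabi}
P_\phi=\gamma\log|z|^2+G(\phi-\log|z|^2)=\gamma\phi+\mathsf A(|z|^2e^{-\phi}).
\end{equation}
With $\sigma=\phi-\log|z|^2$, the metric is $G'\,\p\bp\phi+G''|\p\sigma|^2$. Along a line $y=\text{const}$ this splitting is holomorphic. The eigenvalues of $R(z\p_z,\cdot)$ are therefore $-(\log G')''$ and $-(\log G'')''$. They are positive by the concavity of $\Theta$, and comparable to $|z|^2$ near $z=0$. Thus
\begin{equation}\label{free}
\p_z\text{ is positive for }P_\phi\text{ wherever }\phi\text{ is strictly plurisubharmonic.}
\end{equation}

\begin{proposition}\label{start}
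The class $[\omega]$ contains a metric which is smooth off $q$, has a conical point at $q$, and has a potential $P_\phi$ on $\C\times B$. Moreover, there are a finite set $\mathscr F$, a smooth line field $\ell$ on $X\setminus(\mathscr F\cup\{q\})$ and a compact set $K\subset X\setminus(\Gamma\cup\mathscr F)$ such that $\ell$ is positive outside $K$ and the bisectional curvature is positive on $\mathscr F$.
\end{proposition}

\begin{proof}
Near $Y=0$ we have $\sigma_0:=2\log\Phi_0=\log|x_0|^2+\phi(Y)$, where $\phi$ is even and strictly plurisubharmonic. Bend $\phi$ at $0$ so that $D\phi(u',v')>0$ there for all nonzero $u',v'$, and change $\sigma_0$ accordingly. The quartic part of $P_\phi$ at $o=(0,0)$ is $\gamma\phi_4-c|z|^2\phi_2-c'|z|^4$. Here $\phi_j$ is the part of $\phi$ of degree $j$, and $c,c'>0$. Hence the bisectional curvature at $o$ is positive.

Write $\pi^*\omega=\sq\p\bp(\gamma\log(1+|z|^2)+\phi_0)$ with $\phi_0$ smooth on $\P^1\times B$. The function $\phi_0(\infty,y)$ is pluriharmonic, so we may assume that it vanishes. Then
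\[
\psi:=P_\phi-\gamma\log(1+|z|^2)-\phi_0=G(\sigma_0)+O(|\zeta|)\qquad(\zeta\to0).
\]
Extend $\psi$ to a ball about $q$ by patching it with $G(\sigma_0)$, using a cut-off function of $Y$. The form $\omega+\sq\p\bp\psi$ has potential $G(\sigma_0)+O(e^{\sigma_0/2})$ near $q$, so $q$ is a conical point.

Let $s_i$ be sections of an ample Hermitian line bundle which define $\Gamma$. For small $\eps$ the function $\psi'=\eps\log\sum|s_i|^2$ is strictly $\omega$-plurisubharmonic. For large $C$, the regularized maximum of $\psi-C$ and $\psi'$ equals $\psi-C$ near $\Gamma$ and extends to $X$ by $\psi'$. This gives the metric.

We have $-z\p_z=\xi+O(|\zeta|)$. By \eqref{free} and \eqref{conepos}, the fields $-z\p_z$ and $\xi$ patch to a positive vector field near $\Gamma$, away from $q$ and from a small ball about $o$. In that ball every nonzero vector is positive. Extend the field to $X\setminus\{q\}$ with a finite zero set $\mathscr F$, and let $\ell$ be its span. Finally, bend the metric at the points of $\mathscr F$ outside that ball.
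\end{proof}

By \eqref{free}, we may later replace $\phi$ by any strictly plurisubharmonic function that agrees with it outside a compact subset of $B$. Such a change preserves the class, uniform RC-positivity on $\C\times B$, and the form \eqref{cone} at $q$. We shall temporarily use a degenerate choice:
\begin{equation}\label{flat}
\phi=\phi(0)+e^{-1/|y|^2}\qquad\text{near }y=0 .
\end{equation}
It is obtained as the regularized maximum of $\phi+\eps\chi\log|y|^2$ and $e^{-1/|y|^2}-C$ on a small ball, where $\chi$ is a cut-off function.

The same device, applied to $|Y|^2$ and $\frac14+|Y-e_1|^2$, gives a strictly plurisubharmonic function $\varrho_1$ on $\C^m$. It equals $|Y|^2$ outside the ball $|Y-e_1|<1/4$, is positive on that ball, and equals $\frac14+|Y-e_1|^2$ near $e_1$. For a function $\theta$ of $s=\log|z|^2$ with values in $[0,1]$, put
\[
\varrho(z,y)=(1-\theta)|y|^2+\theta|z|^2\varrho_1(y/z).
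\]

\begin{lemma}\label{node}
There is $\eps_0>0$ with the following property. Suppose that $\theta=0$ for $|z|\ge\eps_0$ and that the first four derivatives of $\theta(s)$ are bounded by $\eps_0$. Replace $|y|^2$ by $\varrho$ in \eqref{flat}. Then \eqref{calabi} still defines a uniformly RC-positive K\"ahler metric on $\{y\ne0\}$.
\end{lemma}

\begin{proof}
Only the region where $|z|\le\eps_0$ and $|y/z-e_1|\le1/4$ is affected. There we use the coordinates $z$ and $Y=y/z$, so that $\varrho=|z|^2\hat\varrho(s,Y)$. The potential is
\[
A(z)+h(z)e^{-1/\varrho}+O(e^{-2/\varrho}),
\]
where $h>0$ is smooth and $A$ defines a metric of positive Gauss curvature. The $Y$-block of the Levi form of the second term is $he^{-1/\varrho}\varrho^{-1}N$, with
\[
N=\hat\varrho^{-1}\p\bp_Y\hat\varrho+(\varrho^{-1}-2)|\p_Y\log\hat\varrho|^2 .
\]
We have $\p_s^2(1/\varrho)=(1+O(\eps_0))/\varrho$ and $|\p_s^2N|\le C(1+\eps_0/\varrho)N$.

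Take $u=\p_z$ at fixed $Y$. Multiply the two components of $v$ by holomorphic factors that make $\Delta A$ and $he^{-1/\varrho}\varrho^{-1}$, respectively, critical at the point. For small $\eps_0$, these two diagonal blocks contribute at least $c|v|^2$ to \eqref{lower}. Every other term is $O(|z|^{-C}e^{-1/(2\varrho)})|v|^2$.
\end{proof}

Suppose that $\theta=1$ near $z=0$, and put $w=y-ze_1$. Near the curve $C_0=\{w=0\}$ we have $\varrho=\frac14|z|^2+|w|^2$. Hence, for small $z\ne0$ and $|w|\le|z|^2$, the potential is
\begin{equation}\label{nodeform}
\begin{gathered}
A(z)+e^{-f_0(z)}|w|^2+\mathcal E,\qquad f_0=4|z|^{-2}+O(\log|z|),\qquad \Delta f_0\ge|z|^{-4},\\
|\nabla_z^i\nabla_w^j\mathcal E|\le Ce^{-f_0}|z|^{-C}|w|^{4-j}\qquad(i+j\le4).
\end{gathered}
\end{equation}
Here $A$ is smooth with positive Gauss curvature, and the derivatives of $f_0$ are $O(|z|^{-C})$.

\section{Positive holomorphic sectional curvature along a line field}\label{s5}

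\begin{proposition}\label{hsc}
In Proposition~\ref{start} we may also assume that $R(u,u)>0$ for every nonzero $u\in\ell$.
\end{proposition}

\begin{proof}
Near $K$ we use normal charts $x=(z,w)$ with uniform bounds. In these the potential is $|x|^2+O(|x|^4)$, and $\p_z$ spans $\ell$ at the centre. Fix real linear coordinates $\lambda_1,\dots,\lambda_{2n}$ on $\C^n$ and $\alpha>0$ such that no $\p\lambda_i$ vanishes on a line within angle $2\alpha$ of $\p_z$. Choose $k$ large, depending only on a bound for the curvature near $K$, and then $\delta\ll1/k$. Cover $K$ by finitely many boxes $B_j=\{|\lambda_i|<\delta\text{ for all }i\}$ in such charts.

Bend along all faces of these boxes. The line field stays positive outside $\bigcup B_j$, and the lower bound for the curvature is almost unchanged. On a neighbourhood $U$ of the faces we obtain $R(v,v)\ge2|v|^4$ for all $v$ within angle $\alpha$ of $\ell$. Since $\delta$ is small and bending is $C^1$-small, we have $DP(v,v)\ge R(v,v)-|v|^4$ in each box.

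The open sets $O_j=B_j\setminus\bigcup_{i<j}\bar B_i$ are disjoint, and their boundaries lie in $U$. Choose cut-off functions $\chi_j$, compactly supported in $O_j$ and equal to $1$ on $O_j\setminus U$. On $O_j$ add to the potential
\[
\psi=\tfrac14r^2\chi_j\cos\vartheta,\qquad \vartheta=\frac{h+\bar h}{r},\qquad h=w_1+\tfrac12kz^2 .
\]
Since $\p\bp\psi=-\frac14\chi_j\cos\vartheta\,|dh|^2+O(r)$, we get a K\"ahler metric for small $r$.

Let $\zeta(\vartheta)$ be the point of the upper half-plane with $|\zeta|^2=1-\frac12\cos\vartheta$ and $\Re\zeta=-\frac14\sin\vartheta$. Put
\[
v=\p_z+\bigl(\sqrt{rk\zeta}-kz\bigr)\p_{w_1}.
\]
This is a smooth field within angle $\alpha$ of $\ell$. Freezing its value at a point, we have $h_v^2=rk\zeta$ and $h_{vv}=k$. Therefore
\[
r^2\bigl(e^{\sq\vartheta}\bigr)_{v\bar vv\bar v}=k^2(\zeta-\sq)(\bar\zeta-\sq)\,e^{\sq\vartheta}=-\tfrac12k^2 .
\]
The terms containing a derivative of $\chi_j$ are $O(\sqrt r)$. Thus $D\psi(v,v)=\frac18k^2\chi_j+O(\sqrt r)$.

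By \eqref{lower}, the new curvature satisfies $R(v,v)\ge DP(v,v)+D\psi(v,v)>0$ on $O_j$. Replace $\ell$ by $\C v$ near the support of $\chi_j$. In the rest of $O_j$, which lies in $U$, interpolate back to $\ell$ within angle $\alpha$. Finally enlarge $K$ so that it contains the boxes.
\end{proof}

\section{Uniform RC-positivity outside finitely many discs}\label{s6}

We first fix some functions, which do not depend on $X$.

Let $h_0(t)>0$ be smooth, constant for $t\le-1$ and equal to $\frac14e^{-3t/4}$ for $t\ge0$, with $-\frac34\le(\log h_0)'\le0$. Put $F_0=h_0+h_0'>0$. Let $F_1$ be smooth and zero for $t\ge2$, with $F_1''>0$ for $t<2$ and $F_1''=|t|^{-3}$ for $t\le-1$. Let $h_1$ be its average \eqref{avg}. Put $U_i(x)=\int_0^xh_i(\log x')\,dx'$. Up to additive constants, for $x\ge9$ we have $U_0=x^{1/4}$ and $U_1=c\log x$.

Let $b_0(Z)\ge0$ be smooth on $\C$, positive exactly on $|Z|<11$, at least $1$ on $|Z|\le10$, and strictly subharmonic on $1\le|Z|<11$. We take it to be a multiple of $\exp(-1/(121-|Z|^2))$ near the boundary circle, so that $|\nabla^jb_0|\le Cb_0^{0.999}$ for $j\le4$. Let $b_1\ge0$ be smooth, supported in $|Z|\le2$ and subharmonic on $|Z|\ge1$. We take it so large on $|Z|\le1$ that
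\begin{equation}\label{convex}
b_0h_0''+b_1h_1'',\ \ b_0F_0''+b_1F_1''\ \ge\ c(1+|t|)^{-3}\qquad(|Z|\le1,\ t\le3).
\end{equation}

\begin{proposition}\label{discs}
The potential can be changed in a small neighbourhood of $K$ so that the metric is smooth and uniformly RC-positive outside $q$ and finitely many disjoint closed discs. Each disc is $\{|Z|\le2,\ y=0\}$ in a chart $\{|Z|<4,\ |y|<r_2\}$. In this chart, a constant multiple of the metric has potential $A(Z)+Q_f(Z,\log|y|^2)$, with the following properties.
\begin{enumerate}
\item $A$ has positive Gauss curvature.
\item $F=f+f_t=f_0(Z)+\eps b_1(Z)F_1(t-t_1)$, where $t_1$ is a constant and $\Delta f_0>0$ for $|Z|\ge1$. The number $\eps>0$ may be taken arbitrarily small.
\item At each point there is $u=\p_Z+\mu E$ with $|\mu|\le C(1+|t|)^3$ and $f_{u\bar u},F_{u\bar u}\ge c$.
\end{enumerate}
\end{proposition}

\begin{proof}
Enlarge $K$ so that $\ell$ is positive on $\p K$ too. Let $K'$ be a compact neighbourhood of $K$ disjoint from $\Gamma\cup\mathscr F$. In the normal charts of Section~\ref{s5}, Proposition~\ref{hsc} gives constants $\mu_0,c_0,C_0>0$ such that, at all centres in $K'$,
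\begin{equation}\label{back}
R(u,v)\ge c_0|v_z|^2-C_0|v'|^2\qquad\text{for }u=\p_z+u',\ |u'|\le\mu_0 .
\end{equation}
We choose a large integer $N$ and put
\[
\rho=N^{-m-2},\qquad \delta=\rho^8,\qquad r=\rho^{20},\qquad s=\frac1{20(m+2)},
\]
so that $r^{-s}=N$. Afterwards we choose $r_1\ll r$, then $r_2\ll r_1$, and finally a small scale $\eta$. The symbol $o(1)$ denotes a quantity that these successive choices make as small as we wish.

\smallskip
\noindent\emph{Step 1. An arrangement of hyperplanes.}
Let $\{p_j\}$ be a maximal $\eta$-separated subset of $K'$. Let $x_j=(Z_j,y_j)$ be the normal coordinates at $p_j$ divided by $\eta$. Each $p_j$ has a bounded number of net points within distance $100\eta$. The transitions between these rescaled charts differ by $O(\eta)$ from affine unitary maps preserving the splitting $\C\times\C^m$.

Fix unit linear forms $l_1,\dots,l_{2m-1}$ on $\C^m$, any $m$ of which are independent. Given shifts $c_{ji}$ in the unit disc, attach to $p_j$ the functions
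\[
\lambda=l_i(y_j)-c_{ji}-\nu,\qquad 1\le i\le2m-1,\quad \nu\in N^{-1}\Z[\sq],\quad|\nu|\le10 .
\]
In chart $j$, consider all functions attached to points within $100\eta$ of $p_j$. Restrict them to $Z_j=0$ and linearize them at $y_j=0$. We claim that the shifts can be chosen so that, for every $j$:
\begin{itemize}
\item[$(*)$] if at most $m+1$ of these affine functions all have modulus less than $\rho$ at some point of $|y_j|\le50$, then $|\sum c_i\,d\lambda_i|\ge\rho|c|$ for all $c$. In particular there are at most $m$ of them.
\end{itemize}

Choose the shifts independently and uniformly at random. Two functions with the same shift differ by at least $1/N$, so a set violating $(*)$ involves distinct shifts. For a given set, the differentials are not random. If $|\sum c_i\,d\lambda_i|<\rho$ for some unit vector $c$, then a violation forces $|\sum c_i\lambda_i(0)|\le C\rho$. This has probability $O(\rho^2)$. Hence $(*)$ fails for a given $j$ with probability $O(N^{2m+2}\rho^2)=O(N^{-2})$. Each of these events is independent of all but a bounded number of the others. For large $N$, the Lov\'asz local lemma \cite{EL75} shows that all of them can be avoided.

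Let $\beta$ be a smooth function on $\C$ equal to $|\lambda|^{2-s}$ for $|\lambda|\ge1$. Let $\chi$ be a cut-off function equal to $1$ on $|x|\le2$ and supported in $|x|\le3$. We add $\eta^4\Psi$ to the potential, where
\[
\Psi=-N^{-2-s/2}\sum_j\chi(x_j)^2\sum_{\lambda\text{ attached to }p_j}r^{2-s}\beta(\lambda/r).
\]

\smallskip
\noindent\emph{Step 2. The axes.}
Consider a set of $m$ functions $\lambda$. Suppose that one of them is attached to some $p_j\in K$, and the others to points within $7\eta$ of $p_j$. Suppose also that their linearizations have modulus at most $\rho^2$ at a point of $|y_j|\le4$. For each such set we fix one such $j$. By $(*)$ the linearizations have a unique common zero $y^0$, and $|y^0|\le5$. Put $Z=Z_j$ and $y=y_j-y^0$. We call $\{y=0\}$ an \emph{axis} and $\{|Z|\le12,\ |y|\le2\rho^2\}$ its \emph{tube}.

By $(*)$, for small $\eta$ the tubes are disjoint. On a tube, every other function $\lambda$ occurring in $\Psi$ has modulus at least $\rho/2$. The $m$ terms of $\Psi$ defining the axis are supported in $|Z|\le10+O(\eta)$.

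In each tube we add $\eta^4(\Psi_1+\Psi_2+\Psi_3)$ to the potential. Let $\chi_1(y)$ be a cut-off function equal to $1$ for $|y|\le1$ and to $0$ for $|y|\ge2$.
\begin{itemize}
\item The main term is
\[
\Psi_1=-\delta\,\chi_1(y/\rho^2)\,r_2^{1/2}\sum_{i=0,1}b_i(Z)\,U_i(|y|^2/r_2^2).
\]
\item $\Psi_2$ is a bending along the circle $\{|Z|=11,\ y=0\}$, chosen before $r_1$. It satisfies $D\Psi_2\ge-o(1)$. Near the circle, $R+D\Psi_2\ge2|u|^2|v|^2$ for all the curvature tensors $R$ in \eqref{back}.
\item Write the potential obtained in Step~1 as $\eta^2|x_j|^2+\eta^4\psi(Z,y)$, and put
\[
\Psi_3=-\chi_2(Z)\,\chi_1(y/r_1)\bigl(\psi(Z,y)-\psi(Z,0)\bigr).
\]
Here $\chi_2=1$ for $|Z|\le5$ and $\chi_2=0$ for $|Z|\ge6$.
\end{itemize}

On $\{|Z|\le5,\ |y|\le r_1\}$ the potential divided by $\eta^2$ is now, up to a pluriharmonic function, $A(Z)+\int_{-\infty}^te^{t'}(1-f)\,dt'$. Here $t=\log|y|^2$ and
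\[
A=|Z|^2+\eta^2\psi(Z,0),\qquad f=\eps\sum_ib_i(Z)h_i(t-t_1),
\]
with $\eps=\eta^2\delta r_2^{-3/2}$ and $t_1=\log r_2^2$. We replace the integral by $Q_f$, using a cut-off function supported in this set and equal to $1$ on $\{|Z|\le\frac92,\ |y|\le r_1/2\}$. Outside the \emph{core} $\{|Z|<4,\ |y|<3r_2\}$, this last change is $O(\eta^4)$ in $C^4$.

\smallskip
\noindent\emph{Step 3. Positivity outside the cores.}
Suppose that uniform RC-positivity fails at a sequence of points outside the cores, with $\eta\to0$. Only boundedly many terms are present near each point. After passing to a subsequence, the rescaled configurations converge, and the points converge in $X$ to some $p\in K'$. In the limit all the $\lambda$ are affine functions of $y$ alone. The curvature tensors converge to
\[
R_p+D\Psi+D\Psi_1+D\Psi_2+D\Psi_3 ,
\]
where $R_p$ is the original curvature at $p$. It suffices to find a positive vector $u=\p_Z+u'$ for this tensor. We shall always take $|u'|\le\mu_0$.

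Call $\lambda$ \emph{near} if $|\lambda|\le r$ at the point and the point lies in the support of the corresponding $\chi$. If $|\lambda|>r$, then
\begin{align*}
(\chi^2|\lambda|^{2-s})_{u\bar uv\bar v}&=c\chi^2|\lambda|^{-2-s}|\lambda_u\lambda_v|^2+O\bigl(\chi|\lambda|^{-1-s}|\lambda_u\lambda_v||v|+|\lambda|^{-s}|v|^2\bigr)\\
&\ge\tfrac c2\chi^2|\lambda|^{-2-s}|\lambda_u\lambda_v|^2-C|\lambda|^{-s}|v|^2 .
\end{align*}
If $\lambda$ is near and $\lambda_u=0$, the corresponding term is $O(r^{-s})|v|^2$. The sum of all these errors is $O(N^2)|v|^2$.

If $p\in K$, then some $\chi(x_j)$ equals $1$ at the point. For each $i$, one of the functions attached to $p_j$ with differential $l_i$ satisfies $r<|\lambda|\le2/N$. Moreover $\sum_i|l_i(u')l_i(v')|^2\ge c|u'|^2|v'|^2$, since at most $m-1$ of the $l_i$ vanish on a nonzero vector. Hence, \emph{provided that $\lambda_u=0$ for all near $\lambda$},
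\begin{equation}\label{arr}
D\Psi(u,v)\ge cN^{s/2}|u'|^2|v'|^2-o(1)|v|^2 .
\end{equation}
If $p\notin K$, the same holds without the first term. We distinguish three cases.

\smallskip
(a) \emph{The point is in no tube, or $|y|\ge\rho^2$, or $|Z|\ge11$, or both $|y|\ge3r_2$ and $b_0\le|y|^{10}$.} Then $D\Psi_1=o(1)$ and $D\Psi_3=0$. If $p$ is not interior to $K$, the vector $u=\p_Z$ is positive by \eqref{arr}. If $p$ is interior to $K$, at most $m-1$ functions are near. Indeed, $m$ near functions would define an axis, and the point would satisfy $|y|\le\sqrt m\,r/\rho$ and $|Z|\le10$. Take $u'$ in the common kernel of the near functions, with $|u'|=\mu_0$, and apply \eqref{back} and \eqref{arr}.

\smallskip
(b) \emph{$3r_2\le|y|\le\rho^2$ and $b_0\ge|y|^{10}$.} Put $e=\delta b_0|y|^{-3/2}$ and take
\[
|u'|^2=\min\bigl(\mu_0^2,\ |y|^{1/4}/e\bigr).
\]
If $|y|\le\rho^{18}$, we take $u'$ parallel to $y$. Otherwise we take it parallel to the projection of $y$ onto the common kernel of the near functions. By $(*)$ this projection differs from $y$ by at most $\sqrt m\,r/\rho\le\sqrt m\,\rho|y|$. Put $\hat u=|u'|/|y|$ and $\hat v=|v'|/|y|$, and note that $\hat u\ge|y|^{-1/8}$.

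On $\C^m$ one has $D(-|y|^{1/2})(y,v')\ge c|y|^{-3/2}|v'|^2$ and $D(-\log|y|^2)(y,v')\ge0$. The first inequality persists for nearly radial directions. For $|y|\ge\rho^{18}$ the logarithmic term of $\Psi_1$ is negligible, because $r_2$ is small. So the part of $D\Psi_1(u,v)$ without $Z$-derivatives is at least $ce|y|^2\hat u^2\hat v^2$. Since $|\nabla^jb_i|\le Cb_0|y|^{-0.01}$, the remaining part is bounded by
\[
Ce|y|^{1.99}\bigl(\hat u(|v_Z|+\hat v)^2+\hat u^2|v_Z|(|v_Z|+\hat v)\bigr).
\]
Consequently
\begin{equation}\label{sink}
D\Psi_1(u,v)\ge c\,e|u'|^2|y|^{-2}|v'|^2-Ce|u'|^2|y|^{-0.02}|v_Z|^2 .
\end{equation}

Two kinds of terms remain: $\Psi_3$ and, when $|y|\le\rho^{18}$, the $m$ terms of $\Psi$ that define the axis. They are supported where $b_0\ge1$. Their derivatives of order $j\ge1$ in $y$ are $o(\delta|y|^{1/2-j})$, and their pure $Z$-derivatives are $o(1)$. For $\Psi_3$ this follows from the bound $C_Nr_1^{1-j}$ on $|y|\le2r_1$. For the others it follows from the bounds $O(1)$ for $j=1$ and $O(r^{2-s-j})$ for $2\le j\le4$. Adding these terms to $\Psi_1$ only changes the constants in \eqref{sink}, up to an error $o(1)|v_Z|^2$. The rest of $\Psi$ satisfies \eqref{arr}.

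The coefficient of $|v_Z|^2$ in \eqref{sink} is $O(|y|^{0.23})=o(1)$. If $|u'|<\mu_0$, the coefficient of $|v'|^2$ is $c|y|^{-7/4}$, which is large. If $|u'|=\mu_0$, then \eqref{arr} supplies a large coefficient. By \eqref{back}, $u$ is positive.

\smallskip
(c) \emph{$|y|\le3r_2$ and $4\le|Z|\le11$.} Take $u=\p_Z$. The terms other than $D\Psi_1$ add up to at least $\frac12c_0|v_Z|^2-C_1|v'|^2$, where $C_1$ is independent of $r_2$. They add up to at least $|v|^2$ in a neighbourhood of the circle which is also independent of $r_2$. Since $\Delta b_0\ge0$ here, we have $|\nabla\Delta b_0|^2\le C\Delta b_0$. Cauchy--Schwarz then gives
\[
D\Psi_1(\p_Z,v)\ge c\,\delta r_2^{-3/2}(\Delta b_0)|v'|^2-Cr_2^{1/2}|v_Z|^2 .
\]
Outside that neighbourhood $\Delta b_0$ is bounded below. So $u$ is positive when $r_2$ is small.

\smallskip
\noindent\emph{Step 4. The cores.}
By \eqref{back} and \eqref{arr}, the Gauss curvature of $A$ is at least $c\eta^2$. For $|Z|\ge1$ take $\mu=0$. For $|Z|<1$ take $\mu=C(1+|t-t_1|)^3$ and use \eqref{convex}. In both cases $f_{u\bar u},F_{u\bar u}\ge c\eps$.

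Apply Lemma~\ref{radial} with $M=C(1+|t-t_1|)^3$ and $\kappa=c\eta^2$. Its last hypothesis holds because
\[
\eps M^Ce^{t-f}\le C\eta^2\delta r_2^{1/2}.
\]
At the points with $y=0$ and $|Z|>2$ the metric is smooth, and the estimate extends to them by continuity. This proves the proposition, with $f_0=\eps F_0(-1)\,b_0$, after shrinking the charts.
\end{proof}

\section{A totally geodesic curve through the singular discs}\label{s7}

We now insert \eqref{flat} and the modification of Lemma~\ref{node} near $\Gamma$, with $\theta=1$ for $|z|\le4\delta_0$. Here $\delta_0$ is small enough for \eqref{nodeform} to hold. The metric is then smooth and uniformly RC-positive outside $\Gamma$ and the singular discs of Proposition~\ref{discs}.

\begin{definition}
A smooth holomorphic curve is \emph{adapted} near a point if it equals $\{w=0\}$ in coordinates for which some potential has the form
\begin{equation}\label{adapted}
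A(z)+|w|^2_{H(z)}+\Re\sum c_{ij}(z)w_iw_j+O(|w|^3),
\end{equation}
subject to two conditions. First, $A$ has positive Gauss curvature. Second, the curvature of $H$ is $\vartheta\,\mathrm{Id}+\Theta^0$, with $\Theta^0$ trace-free and $|\Theta^0|<c_n\vartheta$. The small dimensional constant $c_n$ is fixed in Section~\ref{s8}.
\end{definition}

The curve $C_0\setminus\{o\}$ is adapted near $o$. So are the annuli $\{2<|Z|<4,\ y=0\}$ around the singular discs. In these cases $\Theta^0=0$.

\begin{proposition}\label{curve}
After a further change of the potential, there is a holomorphically embedded, simply connected plane domain $\Sigma\subset X$ with the following properties.
\begin{enumerate}
\item The metric is smooth and uniformly RC-positive outside $\Gamma$ and the singular discs. Near these sets it has the forms described above, in slightly perturbed coordinates.
\item In these coordinates, $\Sigma$ contains the discs $\{|Z|\le3,\ y=0\}$. It meets $\Gamma$ only at $o$, and it coincides with $C_0$ near $o$.
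\item $\Sigma$ is adapted away from $o$ and the singular discs.
\end{enumerate}
\end{proposition}

\begin{proof}
\noindent\emph{Step 1. Approximation.}
Let $P_\alpha$ be local potentials of $\omega$. Glue the local cotangent bundles by the holomorphic translations $\p(P_\alpha-P_\beta)$. This gives a holomorphic affine bundle over $X$. For each metric $\omega+\sq\p\bp\psi$, the forms $\p(P_\alpha+\psi)$ define a section of it, which we denote by $\p P$. Let $\mathscr L$ be the complex manifold of affine lines in its fibres.

Let $S\subset\C$ consist of a central closed disc, one further closed disc for each singular disc, and disjoint radial segments joining the central disc to the others. Choose a smooth embedding $\iota_0:S\to X$ which is holomorphic near the discs. It should parametrize $C_0\cap\{|z|\le3\delta_0\}$ and the sets $\{|Z|\le\frac72,\ y=0\}$, and the arcs should avoid $\Gamma$. This is possible because $2n\ge4$.

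Lift $\iota_0$ to $\Lambda_0:S\to\mathscr L$ as follows. Over the discs, take the line through $\p P$ with direction $dz$ or $dZ$. This is holomorphic, since the normal derivatives of the model potentials vanish there. Over the arcs, take the line through $\p P$ with direction $g(\cdot,\overline{\iota_0'})$. The two definitions agree near the junctions.

We use Mergelyan's theorem for manifold-valued maps; see \cite[\S3.8]{For17} and \cite{FFW20}. It states that a smooth map from such a set $S$ to any complex manifold, holomorphic near the discs, can be approximated in $C^k(S)$ by maps holomorphic on neighbourhoods of $S$. Let $\Lambda$ be a close approximation of $\Lambda_0$, with $k$ large. Its projection $\iota$ to $X$ is an embedding near $S$.

\smallskip
\noindent\emph{Step 2. Moving the models.}
We arrange that $\p P\in\Lambda$ over slightly smaller discs. Near a singular disc, choose holomorphic coordinates $(Z',y')$ close to $(Z,y)$ such that the new curve is $\{y'=0\}$ and $dZ'$ is the direction of $\Lambda$. The model potential evaluated at $(Z',y')$, plus a small pluriharmonic function, then has its differential in $\Lambda$. Patch it with the old potential by a fixed cut-off function equal to $1$ near $\{|Z|\le3.2,\ y=0\}$. In the patching region the change is $C^4$-small.

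Near $\Gamma$, use the trivialization given by the model potential $P$. Write the new curve as $(z,\mathsf y(z))$, and write
\[
\Lambda=k_1(z)\cdot dy+\C\,(dz+k_2(z)\cdot dy).
\]
Here $\mathsf y-ze_1$, $k_1$ and $k_2$ are small. The image of $\mathsf y$ is a graph over a disc in the $y_1$-axis. So any holomorphic covector field along it is the differential of a holomorphic function which is affine in $y_2,\dots,y_m$. Choose small holomorphic functions $\alpha,\beta$ near $\{|y|\le2\delta_0\}$, and a biholomorphism $\phi_1$ close to the identity, such that at the points $\mathsf y(z)$
\[
\gamma\,d\beta=-k_1\cdot dy,\qquad d\alpha=e^\beta(k_2\cdot dy-z\,d\beta),\qquad \phi_1=(e^\beta z+\alpha)e_1 .
\]
Put $(z',y')=(e^{\beta(y)}z+\alpha(y),\phi_1(y))$ and $P'=P(z',y')-2\gamma\Re\beta$. The new curve is $\{y'=z'e_1\}$, and $\p P'\in\Lambda$ along it.

Patch $P'$ with $P$ by a fixed cut-off function of $y$ in the region $\frac32\delta_0\le|y|\le2\delta_0$. On bounded sets of $z$ the change there is $C^4$-small. As $z\to\infty$, the term $-2\gamma\Re\beta$ cancels the change of $\gamma\log|z|^2$ up to $O(|\zeta|)$. So in the patching region the potential near $q$ keeps the form \eqref{cone}, with slightly perturbed cones and a uniform remainder. By \eqref{conepos}, uniform RC-positivity is preserved. We now drop the primes, and $\Gamma$ denotes the closure of the new line $\{y=0\}$.

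Extend each segment to a segment $I$ whose ends lie in the regions where the models hold exactly, at $|z|=\delta_0$ and $|Z|=3.1$. Near $I$ choose holomorphic coordinates such that the curve is $\{w=0\}$, $I$ is real, and $dz$ is the direction of $\Lambda$. Normalize the potential by a pluriharmonic function so that $\Lambda=\C\,dz$. Then $b(z)=P_w(z,0)$ represents $\p P$ modulo $\Lambda$, and it vanishes near the ends of $I$.

Intrinsically, $b_{\bar z}$ is the class of $g(\cdot,\overline{\iota'})$ modulo the direction of $\Lambda$. By the choice of $\Lambda_0$, both $b$ and $b_{\bar z}$ are small along $I$, with many derivatives. Use a smooth tubular neighbourhood of the arc which is close to a fixed one. Adding a function linear in its normal coordinates makes $b$ vanish on $I$. Adding then a function quadratic in them makes $b_{\bar z}$ vanish on $I$. Both functions are $C^4$-small and vanish near the ends. Thus we may assume that $b=O((\Im z)^2)$.

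\smallskip
\noindent\emph{Step 3. Removing the term $2\Re(b\cdot w)$.}
Let $J$ be a compact interval in the interior of $I$, outside which the models hold exactly. Let $d$ be the distance to $I$. We have
\[
2\Re(b\cdot w)=(\Im z)^2\,\Re\bigl(c(\Re z)\cdot w\bigr)+\psi_0,\qquad\psi_0=O(d^4),
\]
where both terms are supported over $J$. By the identity $6\xi_1\xi_2^2=(\xi_1+\xi_2)^3+(\xi_1-\xi_2)^3-2\xi_1^3$, the first term is a finite sum of terms $a(\Re z)\lambda^3$. Here each $\lambda$ is a real linear form in $\Im z$ and $w$.

Bend along $I$ with $\varrho=(\Im z)^2+|w|_{H(z)}^2$, where $H=P_{w\bar w}(z,0)$. Take $\kappa=\kappa(\Re z)$ equal to $1$ near $J$ and supported in the interior of $I$. The terms above vanish to third order on $I$ and do not depend on $M$. So for large $M$, the bisectional curvature along $J$ remains positive after any collection of these terms is subtracted.

We subtract the cubic terms one at a time, in the form
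\[
\psi=\chi\,a(\Re z)\,\lambda^3\chi_0(\lambda/r).
\]
Here $\chi_0$ is compactly supported and equal to $1$ near $0$. The function $\chi$ equals $1$ near $J$ and is supported where the current metric has positive bisectional curvature. Take a constant vector $u\ne0$ with $\p\lambda(u)=0$. The form $\p\bp\psi$ and its derivatives along $u$ and $\bar u$ are $O(r)$. Apply \eqref{lower} with $\nabla_uV=0$ for the current metric. It shows that $u$ stays positive for small $r$. Finally we subtract $\psi_0$ by means of Lemma~\ref{cut}. Up to a small error, the resulting curvature is a convex combination of two tensors of positive bisectional curvature.

Near $I$ the potential is now $P-2\Re(b\cdot w)-M\kappa\varrho^2$, which has the form \eqref{adapted}. Along $I$, bending has added $M\kappa\,\mathrm{Id}$ to the curvature of $H$, and a positive multiple of $M\kappa$ to the Gauss curvature. For large $M$ the curve is therefore adapted near $I$. Let $\Sigma$ be a thin neighbourhood, in the curve, of the union of the segments $I$ and the discs on which they end.
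\end{proof}

\section{Uniformly RC-positive K\"ahler metrics on rationally connected manifolds}\label{s8}

\begin{proposition}\label{remove}
If the number $\eps$ in Proposition~\ref{discs} is small enough, the singular discs can be removed. More precisely, after a change of the potential near a compact subset of $\Sigma\setminus\{o\}$, the metric is smooth and uniformly RC-positive on $X\setminus\Gamma$.
\end{proposition}

\begin{proof}
Let $\mathscr D\subset\Sigma$ be the union of the singular discs. Trivialize the normal bundle of $\Sigma$ holomorphically, and write $H=e^{-f_0}\hat H$ with $\det\hat H=1$. Then $\Delta f_0=\vartheta$, and $\hat H$ has curvature $\Theta^0$. Near $\mathscr D$ and $o$, the metric $\hat H$ extends as a flat metric conformal to the Euclidean metric of the model. After a holomorphic rescaling of the normal coordinates, we may assume that it is Euclidean there.

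Put $t=\log|w|^2_{\hat H}$. Up to the remainders in \eqref{nodeform} and \eqref{adapted}, the potential along $\Sigma\setminus\{o\}$ is locally $A+Q_f$, with
\[
F=f+f_t=f_0+\eps b_1F_1(t-t_1).
\]
The last term is supported over $\mathscr D$, and $t_1$ is now a harmonic function of $z$. We have $\Delta f_0>0$ outside $\mathscr D$ and on its boundary.

\smallskip
\noindent\emph{Step 1. The new profile.}
Take a smoothly bounded, simply connected, relatively compact subdomain of $\Sigma$ containing $\mathscr D$ and $o$. Its Green function with pole at $o$ has no critical points. Compose it with a convex function which is zero near $0$, linear near $\infty$, and strictly convex in between. In this way we obtain a smooth subharmonic function $T_0\ge0$ on $\Sigma\setminus\{o\}$. It vanishes near the boundary of $\Sigma$ and has a logarithmic pole at $o$. We arrange that $T_0\ge3$ and $\Delta T_0>0$ on $\mathscr D$.

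Let $L$ be large. Cut off $T_0$ in the annulus $1/L\le|z|\le2/L$ about $o$. This gives a function $T\ge0$ with compact support in $\Sigma\setminus\{o\}$.

Put $s_*=1+\max_{\mathscr D}T_0$. Choose a smooth convex function $\beta$ such that
\begin{itemize}
\item $\beta=0$ on $[0,\infty)$ and $\beta'=-1$ on $(-\infty,-s_*]$;
\item $\beta''>0$ on $(-s_*,0)$ and $\beta''\ge1/4$ on $[-2,-\frac12]$.
\end{itemize}
Let $\chi$ be a fixed cut-off function with $\chi=1$ on $[-1,\infty)$ and $\chi=0$ on $(-\infty,-2]$. With $k=10^{-3}$ and $s=1+t/L$, define
\[
\tilde F=f_0+\eps\,\chi(s)\,b_1F_1(t-t_1)+kL\bigl(\beta(s)-\beta(s+T)\bigr),
\]
and let $\tilde f$ be its average \eqref{avg}.

The function $F_1$ has bounded slope. So for $-2\le s\le-1$ and large $L$, the first two $t$-derivatives of the middle term are bounded by $C\eps$ and $C\eps/L$, where $C$ is an absolute constant. We require $C\eps<k/8$. This is the only condition on $\eps$. It follows that, for $t\le-L/5$,
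\begin{equation}\label{slope}
-1\le\tilde f_t\le0,\qquad|\tilde f_{tt}|\le1,\qquad 0\le\tilde f-f_0\le2k|t|+C .
\end{equation}
Moreover $\tilde f$ is independent of $t$ for $t\ll0$. Hence $Q_{\tilde f}$ is smooth and nondegenerate in $w$ at $w=0$.

\smallskip
\noindent\emph{Step 2. Choice of the direction.}
We claim that at each point with $t\le-L/5$ over the support of $T$, there is $u=\p_z+\mu E$ with $|\mu|\le|t|^C$ and
\begin{equation}\label{margin}
\tilde f_{u\bar u},\ \tilde F_{u\bar u}\ge c,
\end{equation}
where $c$ and $C$ are independent of $L$. As in Lemma~\ref{radial}, these derivatives are computed with $t_u=\mu$ and $t_{u\bar u}=0$.

Outside $\mathscr D$ take $\mu=-LT_z$. Then $(s+T)_u=0$, and
\begin{equation}\label{hess}
\tilde F_{u\bar u}=\Delta f_0+kL\bigl(\beta''(s)|T_z|^2+|\beta'(s+T)|\,\Delta T\bigr).
\end{equation}
This is at least $\Delta f_0$, except on the cut-off annulus. There $L\Delta T=O(L^3\log L)$, while $\Delta f_0\ge cL^4$ by \eqref{nodeform}. Since $\mu$ does not depend on $t$, the same bounds hold for the average $\tilde f$.

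Over $\mathscr D$, choose $c_1\in(0,\frac12)$ so small that $\beta''(s)-\beta''(s+T)\ge c$ for $-T-c_1\le s\le-\frac12$. There are three ranges.
\begin{itemize}
\item If $s\ge-\frac12$, take the vector of Proposition~\ref{discs}(3). For $s\ge-1$ we have $\tilde F-F=kL\beta(s)$, which is a convex function of $t$ alone. The range $s<-1$ contributes only $O(L^Ce^{-L/2})$ to the average.
\item If $-T-c_1\le s\le-\frac12$, then $\tilde F_{tt}\ge c/L$ by the choice of $\eps$. Also $\tilde f_{tt}=\tilde F_{tt}+O(L^{-2})$. The other second derivatives are $O(L)$, and the mixed ones are $O(1)$. Take $\mu=L^2$.
\item If $s\le-T-c_1$, the middle term of $\tilde F$ vanishes. So \eqref{hess} applies, and it gives $\tilde F_{u\bar u},\tilde f_{u\bar u}\ge cL-C$.
\end{itemize}
This proves \eqref{margin}.

\smallskip
\noindent\emph{Step 3. Patching and error terms.}
For $t\ge-L$ we have $\tilde F=F$. There $Q_{\tilde f}-Q_f$ and its derivatives in $z$ and $t$ are $O(e^{-f_0}L^Ce^{-L})$. Cut this difference off in a unit interval at $t=-L/4$. Patch the resulting functions by a fixed partition of unity on $\Sigma$, using only the model charts near $\mathscr D$ and $o$. Add the result to the potential. The new potential is smooth along $\Sigma\setminus\{o\}$.

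In each chart, on the region affected, the new potential equals
\[
A+Q_{\tilde f}+\Re\sum c_{ij}w_iw_j+\mathcal E,\qquad|\nabla_z^i\nabla_w^j\mathcal E|\le e^{-f_0}|t|^C|w|^{3-j}\quad(i+j\le4).
\]
The $c_{ij}$ vanish near $\mathscr D$ and $o$. The term $\mathcal E$ has three sources. The first is the remainders in \eqref{nodeform} and \eqref{adapted}; here we use $|z|\ge1/L$ near $o$. The second is the cut-off at $t=-L/4$, where $e^{-L}\le|w|^3$. The third is the changes of chart, which alter $z$ and $t$ by $O(|w|)$.

Fix a point $(z_0,w)$ with $w\ne0$. Make a holomorphic linear change of $w$ such that $\hat H=\mathrm{Id}-\Theta^0|z-z_0|^2+O(|z-z_0|^3)$. Apply Lemma~\ref{radial} to $A+Q_{\tilde f}(z,\log|w|^2)$, with its parameter $\eps$ equal to $1$ and $M=|t|^C$. By \eqref{margin} its hypotheses hold for large $L$. We obtain \eqref{radest}, with $\kappa$ and $\nu$ bounded below independently of $L$.

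Keep the same field $V$, and put $\|v'\|^2=e^{-\tilde f}|v'|^2$. By \eqref{slope}, $e^{\tilde f-f_0}\le C|w|^{-4k}$. The term $\Re\sum c_{ij}w_iw_j$ has zero Levi form in $w$. Hence this term and $\mathcal E$ change both $|V|^2$ and $(|V|^2)_{u\bar u}$ by
\[
O\bigl(|t|^C|w|^{1/2}\bigr)\bigl(|v_z|^2+\|v'\|^2\bigr).
\]
This is negligible for large $L$.

Replacing $\log|w|^2$ by $t$ changes the potential by
\[
-|z-z_0|^2e^{-\tilde f}\langle\Theta^0w,w\rangle+O(|z-z_0|^3).
\]
By \eqref{slope}, this changes $(|V|^2)_{u\bar u}$ by at most $C_n|\Theta^0|\,\|v'\|^2$, plus an error of the previous kind. Here $C_n$ depends only on $n$. Wherever $\Theta^0\ne0$, formula \eqref{hess} gives $\nu\ge\Delta f_0=\vartheta$. So this term is absorbed if $c_n=1/(4C_n)$.

Thus the new form is a K\"ahler metric, and $u$ is positive. For fixed $L$ the estimates are uniform as $w\to0$, so they also hold on $\Sigma$.
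\end{proof}

\noindent\emph{The proof of Theorem~\ref{main}.}
The implication $(2)\Rightarrow(3)$ is trivial. The implication $(3)\Rightarrow(1)$ is Yang's theorem \cite{Yang20} that a compact K\"ahler manifold with a uniformly RC-positive Hermitian metric is projective and rationally connected.

Assume (1), and let $\omega$ be a K\"ahler form. If $n=1$, then $X=\P^1$ and we take a round metric. If $n\ge2$, apply Propositions~\ref{start}, \ref{hsc}, \ref{discs}, \ref{curve} and~\ref{remove} in turn. We obtain a form in $[\omega]$ which is a smooth, uniformly RC-positive K\"ahler metric on $X\setminus\Gamma$. In a thin tube $\C\times B$ about $\Gamma$ it is the metric of Lemma~\ref{node}.

Change $\theta$ in the range $|z|\ll1/L$ so that it decreases slowly to zero and vanishes near $z=0$. By Lemma~\ref{node}, uniform RC-positivity is preserved. In a thinner tube the potential is now $P_\phi$, with $\phi$ as in \eqref{flat}. Near $y=0$, replace $e^{-1/|y|^2}$ by its regularized maximum with $\eps'(1+|y|^2)$, where $\eps'$ is very small. Then $\phi$ is smooth and strictly plurisubharmonic. By \eqref{free}, the metric is smooth and uniformly RC-positive on $X\setminus\{q\}$. It has a conical point at $q$, which we remove by Proposition~\ref{smooth}.

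Each step added a global function to the potential. The resulting metric is therefore $\omega+\sq\p\bp\psi$ for some $\psi\in C^\infty(X)$, and (2) follows. \qed

\end{document}
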